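# Testing High-dimensional Covariance Matrices with Two Moments and Unknown Heteroskedasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sample covariance matrix of a data array whose rows and columns are self-normalized simultaneously. The data may have arbitrary unknown scales in both directions, an unknown variance profile, and skewed entries. Only second moments are required. We prove that the largest eigenvalue converges to the Marčenko–Pastur edge, that linear spectral statistics with an observable centering satisfy a central limit theorem (CLT), and that weak factors separate from the noise at the Gaussian threshold. Under the same moment condition, the largest eigenvalue can diverge if only the rows or only the columns are normalized. As an application, we obtain tests of uncorrelatedness that need no knowledge of the variances. Under the elliptical model they attain the power envelope for homoskedastic Gaussian data.

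**Keywords:** Covariance matrix, self-normalization, heavy tails, Sinkhorn scaling, matching polynomial, central limit theorem.

## 1. Introduction

### 1.1. Spectral tests for high-dimensional covariance matrices

Let $\mathbf W$ be a $p\times n$ matrix of i.i.d. standardized variables, with $p/n\to y\in(0,\infty)$. Inference from the eigenvalues of $\mathbf W\mathbf W^\top/n$ rests on three results.

- The largest eigenvalue converges to $b:=(1+\sqrt y)^2$ (Yin, Bai and Krishnaiah, 1988).
- *Linear spectral statistics* (LSS) are asymptotically normal (Bai and Silverstein, 2004; Najim and Yao, 2016).
- A factor produces an eigenvalue beyond $b$ exactly when its strength exceeds $\sqrt y$ (Baik, Ben Arous and Péché, 2005; Benaych-Georges and Nadakuditi, 2012).

This theory assumes equal variances and at least a finite fourth moment. For the almost sure convergence of the largest eigenvalue, the fourth moment is necessary (Bai, Silverstein and Yin, 1988). Both assumptions are doubtful for financial returns.

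### 1.2. Self-normalization and its applications

Yang, Zheng and Chen (2017) consider observations $\mathbf Y_j=\omega_j\boldsymbol\Sigma^{1/2}\mathbf Z_j$ with arbitrary positive scalars $\omega_j$. They remove the $\omega_j$ by passing to $\mathbf Y_j/|\mathbf Y_j|$, and prove a CLT for the LSS of the resulting covariance matrix; see also Li, Wang, Yao and Zhou (2022). This gives tests of $\boldsymbol\Sigma\propto\boldsymbol\Sigma_0$ for a known $\boldsymbol\Sigma_0$.

Their application asks whether idiosyncratic stock returns are uncorrelated, that is, whether a factor is missing. It goes beyond their theory in two ways. The diagonal of $\boldsymbol\Sigma$ is unknown, so they insert an estimate and assess its effect by simulation. In addition, returns may lack the fourth moment that their CLT assumes.

### 1.3. Performance of existing normalizations

Later work shows that these difficulties are intrinsic.

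- *Normalizing one side.* Normalizing the observations leaves the unknown variances in the limiting spectrum. Normalizing the variables gives the sample correlation matrix (Gao, Han, Pan and Yang, 2017) and leaves the $\omega_j$ in it. For i.i.d. entries the two constructions are transposes of each other, and neither removes the effect of heavy tails. The usual CLT holds if and only if $t^3\mathbb P(|W_{11}|>t)\to0$ (Li, Pan, Xie and Zhou, 2024). For heavier tails the quadratic statistic has larger fluctuations (Chen, Pan and Wang, 2026). Outlying eigenvalues also appear, and the largest eigenvalue can diverge even though the variance is finite (Li, Lin, Liu, Xie and Zhao, 2026).
- *Normalizing both sides.* Double standardization is common in practice (Efron, 2009). Landa, Zhang and Kluger (2021), Landa and Kluger (2023) and Landa et al. (2026) estimate row and column scalings that restore the Marčenko–Pastur law. Landa (2020) and Duan, Lyu and Powell (2026) study the concentration of random scalings. The reference point in these works is a deterministic scaling. Such a scaling equalizes variances, but it leaves the fourth-moment obstruction in place.
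- *Editing the data.* With two moments, deleting a small submatrix restores the order of the spectral norm (Rebrova and Vershynin, 2018). This result does not give the sharp constant or the fluctuations.

### 1.4. The model and the aim of this study

We observe a $p\times n$ matrix $\mathbf Y$, which under the null hypothesis of uncorrelatedness has entries

$$Y_{ij}=\sigma_i\,\omega_j\,W_{ij}.\tag{1}$$

Here

1. the $\sigma_i$ and $\omega_j$ are unknown positive random variables, which may depend on each other and on $\mathbf W$ in any way;
2. the $W_{ij}$ are independent and centered, and need not be symmetric or identically distributed;
3. the variances of the $W_{ij}$ are unknown and bounded above and below, and no higher moment need exist.

Model (1) contains the model of Yang, Zheng and Chen with an unknown diagonal $\boldsymbol\Sigma$. It also lets each variable follow its own volatility path. Our aim is to recover all three results of Section 1.1 under (1).

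### 1.5. Summary of main results

Put $y_n=p/n$. Choose positive diagonal matrices $\mathbf D_1,\mathbf D_2$ such that $\mathbf X=\mathbf D_1\mathbf Y\mathbf D_2$ satisfies

$$\sum_{j}X_{ij}^2=1\ \text{ for all } i,\qquad \sum_{i}X_{ij}^2=y_n\ \text{ for all } j,\tag{2}$$

and set $\mathbf R_n=\mathbf X\mathbf X^\top$. The matrix $\mathbf X$ is unique when it exists, so it does not depend on the $\sigma_i$ and $\omega_j$. If $\mathbf Y$ has no zero entry, then $\mathbf X$ exists and is the limit of alternately normalizing rows and columns (Sinkhorn, 1967). We set $\mathbf X=\mathbf 0$ if (2) has no solution. The construction involves no truncation and no tuning parameter.

Theorems 1, 2 and 3 give the limit of the largest eigenvalue, the CLT and the detection threshold for $\mathbf R_n$. To our knowledge they are new even for i.i.d. entries with finite variance.

The proof compares the characteristic polynomial of $\mathbf R_n$ with the matching polynomial of the array $(X_{ij}^2)$. Condition (2) confines the roots of the latter to $[0,(1+\sqrt{y_n})^2]$, however large the data are. The ratio of the two polynomials is a sum over disjoint cycles. Each entry occurs at most once in such a product, which is why two moments can suffice.

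The main difficulty is that the scaling factors depend on all the entries and are not uniformly close to their deterministic counterparts. We show that they extend holomorphically, with uniform bounds, when the squared entries along the cycles are made complex. This is enough to decouple them from the cycles, without symmetry.

**Remark 1.** The recursion and root bound for matching polynomials go back to Heilmann and Lieb (1972), and the link with random signs to Godsil and Gutman (1981). The same root bound is central in Marcus, Spielman and Srivastava (2015). Bordenave, Chafaï and García-Zelada (2022) used the characteristic polynomial to find the spectral radius of a non-Hermitian i.i.d. matrix with two moments. François, Heiny and Hu (2026) treat non-Hermitian self-normalized matrices in this way. Cycle expansions of the kind used below appear in Aizenman, Lebowitz and Ruelle (1987) and Banerjee and Ma (2018).

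Section 2 states the null theory and constructs the tests. Section 3 treats missing factors, and Section 4 concludes. The proofs are in Appendices A–D.

We write $\lambda_1\ge\dots\ge\lambda_p$ for the eigenvalues of $\mathbf R_n$, $\|\cdot\|$ for the spectral norm, $F_y$ for the Marčenko–Pastur law and $\Phi$ for the standard normal distribution function. The positive constants $c,C$ may change from line to line.

## 2. Main Results

### 2.1. The largest eigenvalue and the CLT for the LSS of $\mathbf R_n$

**Assumption A.** For each $n$ the $W_{ij}$ are independent, with $\mathbb EW_{ij}=0$ and $\mathbb EW_{ij}^2\ge c_0>0$. Moreover,
$$\lim_{M\to\infty}\ \sup_{n,i,j}\ \mathbb E\big[W_{ij}^2\mathbb 1_{\{W_{ij}^2>M\}}\big]=0.$$

**Assumption B.** $y_n\to y\in(0,\infty)$.

Assumption A holds for i.i.d. entries from any nondegenerate centered law with finite variance.

**Theorem 1.** *Under Assumptions A and B, equations (2) have a solution with probability tending to one. The empirical spectral distribution of $\mathbf R_n$ converges to $F_y$ in probability, and*
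$$\lambda_1\xrightarrow{P}(1+\sqrt y)^2 .$$

To center the LSS, call a set $\mathcal M$ of positions $(i,j)$ a *matching* if no two of them share a row or a column. Define

$$P_n(\lambda)=\sum_{\mathcal M}(-1)^{|\mathcal M|}\lambda^{p-|\mathcal M|}\prod_{(i,j)\in\mathcal M}X_{ij}^2 .$$

Its roots $\nu_1,\dots,\nu_p$ depend only on the absolute values of the data. They lie in $[0,(1+\sqrt{y_n})^2]$; see Section A.3. Put

$$G_n(f)=\sum_{i=1}^p f(\lambda_i)-\sum_{i=1}^p f(\nu_i).$$

Let $\mathbf T$ be obtained from $(\mathbb EW_{ij}^2)$ by scaling rows and columns so that they sum to $1$ and $y_n$, respectively. The ratio of any two row factors is bounded, and likewise for the column factors. Hence $c/n\le T_{ij}\le C/n$. Absorbing these factors into $\sigma_i$ and $\omega_j$, we assume from now on that $\mathbb EW_{ij}^2=nT_{ij}$.

Since $\|\mathbf T\|^2=y_n$, the numbers
$$\tau_k=y_n^{-k}\operatorname{tr}(\mathbf T\mathbf T^\top)^k$$
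satisfy $1\le\tau_k\le C$. They all equal $1$ when the $W_{ij}$ have equal variances.

Let $\mathcal H$ be the set of functions that are real on $[0,b]$ and analytic on a complex domain containing it. For $f\in\mathcal H$, write
$$f_k=\frac1\pi\int_0^\pi f(1+y+2\sqrt y\cos t)\cos kt\,\mathrm dt .$$

**Theorem 2.** *Under Assumptions A and B, for every $f\in\mathcal H$ that is not affine,*
$$\frac{G_n(f)-\beta_n(f)}{s_n(f)}\xrightarrow{D}N(0,1),$$
*where*
$$\beta_n(f)=2\sum_{k\ge2}\tau_kf_{2k},\qquad s_n^2(f)=2\sum_{k\ge2}k\,\tau_kf_k^2 .$$

**Remark 2.** Under (2), $G_n$ vanishes on affine functions, so joint asymptotic normality follows by linearity. When $\tau_k\equiv1$, the variance equals the one found by Yang, Zheng and Chen for $\boldsymbol\Sigma=\mathbf I$ under four moments. Thus neither the unknown $\sigma_i$ nor the heavy tails increase it. The tails enter only through the observable centering.

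### 2.2. Tests of uncorrelatedness with unknown variances

#### 2.2.1. John's test based on two-way self-normalization

The coefficients of $\lambda^{p-1}$ and $\lambda^{p-2}$ in $P_n$, together with (2), give
$$\sum_i\nu_i^2=p(1+y_n)-\sum_{i,j}X_{ij}^4 .$$
For $f(x)=x^2$ we have $f_2=y$ and $f_k=0$ for $k>2$. Theorem 2 therefore yields a test in closed form.

**Proposition 1.** *Suppose that Assumptions A and B hold and that the $W_{ij}$ have equal variances. Then*
$$\frac1{2y_n}\Big(\operatorname{tr}\mathbf R_n^2-p(1+y_n)+\sum_{i,j}X_{ij}^4\Big)\xrightarrow{D}N(0,1).$$

#### 2.2.2. General tests based on sign flips

For other functions and variance profiles, there is no need to compute $P_n$ or to estimate $\tau_k$. Multiply the entries of $\mathbf X$ by independent uniform random signs, and let $\mathbf R_n^*$ be the resulting covariance matrix. Define
$$\pi_n(f)=\mathbb P\big(\operatorname{tr}f(\mathbf R_n^*)\ge\operatorname{tr}f(\mathbf R_n)\,\big|\,\mathbf Y\big),$$
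where $f$ is extended arbitrarily outside its domain. Sign flips were proposed for heterogeneous noise by Hong, Sheng and Dobriban (2020). The next result shows that they remain valid here although the data need not be symmetric.

**Proposition 2.** *Under the conditions of Theorem 2, $\pi_n(f)$ converges in distribution to the uniform law on $[0,1]$.*

#### 2.2.3. Optimal tests under the elliptical model

Consider the alternative in which the columns of $\mathbf W$, given a uniformly distributed unit vector $\mathbf u$, are i.i.d. $N(\mathbf 0,\mathbf I+h\mathbf u\mathbf u^\top)$, with $0<h<\sqrt y$. Onatski, Moreira and Hallin (2013) prove that this alternative is contiguous to $h=0$. They also find the largest asymptotic power at level $\alpha$ among tests that observe $\mathbf W$ itself and are invariant under rotations and a common change of scale. It equals

$$\Phi\big(\Phi^{-1}(\alpha)+\varrho_h\big),\qquad \varrho_h^2=\sum_{k\ge2}\frac{(h^2/y)^k}{2k}.\tag{3}$$

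**Proposition 3.** *Suppose that Assumption B holds, and let $f(x)=-\log\big((1+h)(y+h)/h-x\big)$. Under the above alternative, with arbitrary $\sigma_i$ and $\omega_j$, the power of the test that rejects when $\pi_n(f)\le\alpha$ converges to (3).*

The $p+n$ unknown scales therefore cost no asymptotic power, although the test keeps its asymptotic level throughout model (1).

## 3. Detecting Missing Factors

Now let
$$Y_{ij}=\sigma_i\,\omega_j\,(W_{ij}+L_{ij}),$$
where $\mathbf L$ is deterministic and has rank at most a fixed number $k_0$. As before, $\mathbb EW_{ij}^2=nT_{ij}$. Random factors independent of $\mathbf W$ are covered by conditioning.

**Theorem 3.** *Suppose that Assumptions A and B hold and that $\max_{i,j}|L_{ij}|\to0$.*

*(i) We have $\lambda_{k_0+1}\xrightarrow{P}b$.*

*(ii) If the $k_0$ largest singular values of $\mathbf L/\sqrt n$ converge to finite limits $\theta_1\ge\dots\ge\theta_{k_0}$, then for $k\le k_0$,*
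$$\lambda_k\xrightarrow{P}\begin{cases}(1+\theta_k^2)(y+\theta_k^2)/\theta_k^2,&\theta_k^2>\sqrt y,\\[2pt] b,&\theta_k^2\le\sqrt y.\end{cases}$$

**Remark 3.** These are the limits for homoskedastic Gaussian noise. In case (ii), for every sufficiently small $\eta>0$, the number of eigenvalues above $b+\eta$ consistently estimates the number of factors with $\theta_k^2>\sqrt y$. The condition on $\max|L_{ij}|$ asks that the factors be spread out. A factor of critical strength that is spread evenly has entries of order $n^{-1/2}$.

## 4. Conclusions

Normalizing rows and columns simultaneously restores the spectral edge, the CLT and the detection threshold under second moments and unknown heteroskedasticity. It yields feasible tests of uncorrelatedness that attain the Gaussian power envelope under the elliptical model.

The results are asymptotic, and several questions remain open. We prove nothing about the smallest eigenvalue. Accordingly, $\mathcal H$ contains $\log(x+t)$ for $t>0$ but not $\log x$. We do not treat residuals from fitted factor models, or the fluctuations of $\lambda_1$.

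## Appendix A. The Scaling Factors and the Matching Polynomial

### A.1. Regular arrays

We regard the rows and columns as the two sides of a complete bipartite graph with vertex set $V$. The letter $i$ denotes a row, $j$ a column, $u,v$ arbitrary vertices, and $e=(i,j)$ an edge. Put $r_i=1$ and $r_j=y_n$. For an array $K$ on the edges and a function $\varphi$ on $V$, write
$$K(v)=\sum_{e\ni v}K_e,\qquad K^M_e=\min(K_e,M/n),\qquad \nabla\varphi_e=\varphi_i-\varphi_j .$$

A *potential* for $K$ is a solution of

$$\sum_{e\ni v}K_e\,\mathrm e^{\nabla\varphi_e}=r_v,\qquad v\in V.\tag{A.1}$$

We write $S_e=K_e\mathrm e^{\nabla\varphi_e}$, $a_i=\mathrm e^{\Re\varphi_i}$ and $a_j=\mathrm e^{-\Re\varphi_j}$. If $K\ge0$ and $\varphi,\varphi'$ are real potentials, then
$$\sum_eK_e\big(\mathrm e^{\nabla\varphi_e}-\mathrm e^{\nabla\varphi'_e}\big)(\nabla\varphi_e-\nabla\varphi'_e)=0 .$$
All terms are nonnegative, so $S$ is unique. If the support of $K$ is connected, $\varphi$ is unique up to a constant.

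For the data we take $x_e=W_e/\sqrt n$ and $K_e=x_e^2$. Then $X_e=x_e\mathrm e^{\nabla\varphi_e/2}$ and $T_e=\mathbb EK_e$. For later use, we note that Theorem 1 and all the lemmas below need only $\max_v|T(v)-r_v|\to0$, rather than $T(v)=r_v$.

Let
$$\psi(M)=(1+\sup_ny_n)\sup_{n,e}\mathbb E\big[W_e^2\mathbb 1_{\{W_e^2>M\}}\big].$$
Assumption A implies that $\mathbb P(W_e^2\ge c_0/4)\ge c$. We can therefore fix $\kappa\in(0,1/2)$ such that, for any $v,v'$ on the same side, the expected number of $u$ with $K_{vu},K_{v'u}\ge2\kappa/n$ is at least $3\kappa n$.

A nonnegative array $K$ is called *$\delta$-regular* if the following hold.

- **(R1)** For any $v,v'$ on the same side, possibly equal, at least $(2\kappa-\delta)n$ vertices $u$ satisfy $K_{vu},K_{v'u}\ge(2\kappa-\delta)/n$.
- **(R2)** $|K^M(v)-r_v|\le\psi(M)+\delta$ for all $v$ and all integers $1\le M\le1/\delta$.
- **(R3)** At most $\delta n$ vertices satisfy $K(v)>r_v+\delta$.

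The vertices in (R3) are *heavy*, and the others are *light*. No upper bound is imposed on $K(v)$ at heavy vertices. An edge is *strong* if $K_e\ge\kappa/n$. A set of edges is *sparse* if it has at most $\sqrt n$ elements and maximum degree at most $4$.

In this appendix $\delta$ is any sequence with $\delta\to0$ and $\delta\ge n^{-1/4}$. Statements hold for large $n$, and $o(1)$ terms are uniform over all $\delta$-regular arrays. The definition gives the following stability property, for some constant $C_1\ge8$.

- **(S)** If $K$ is $\delta$-regular, $K'\ge0$, and $(1-\delta)K\le K'\le K$ outside a sparse set, then $K'$ is $C_1\delta$-regular.

**Lemma A.1.** *There is a sequence $\delta\to0$, with $\delta\ge n^{-1/10}$, such that for each fixed $c>0$ the data array is $c\delta$-regular with probability at least $1-\mathrm e^{-\sqrt n}$. Moreover, uniformly in $v$ and $e$,*

$$\mathbb P\big(K(v)>r_v+c\delta\big)=o(1),\quad \mathbb E\big[K_e\mathbb 1_{\{K_e>c\delta\}}\big]=o(1/n),\quad \mathbb E\big[|x_e|\min(K_e/\delta,1)\big]=o(1/n).\tag{A.2}$$

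*Proof.* Truncation shows that $\iota_n:=\max_v\mathbb E|K(v)-r_v|\to0$. Let $\delta\ge n^{-1/10}$ tend to zero so slowly that $\iota_n=o(\delta^2)$ and $\psi(n^{1/4})=o(\delta)$. By Markov's inequality, the probability in (A.2) is $o(\delta)$.

The row sums are independent, and so are the column sums. By Hoeffding's inequality and a union bound, (R1), (R2) and (R3) fail with probability at most a polynomial in $n$ times $\mathrm e^{-c'n}$, $\mathrm e^{-c'\delta^4n}$ and $\mathrm e^{-c'\delta^2n}$, respectively.

The second quantity in (A.2) is at most $\psi(c\delta n)/n$. For the third, split according to whether $W_e^2\le n^{1/4}$, and use $\min(K_e/\delta,1)\le|x_e|/\sqrt\delta$ when it is not. This gives the bound $n^{-1}\big(Cn^{-3/8}/\delta+\psi(n^{1/4})/\sqrt\delta\big)$. ∎

### A.2. Real and complex potentials

**Lemma A.2.** *Let $K$ be $\delta$-regular. Let $0<a_v\le2$ be weights with $a_v\ge1/2$ for all but $\delta n$ vertices. Then for $t\in\{1,2\}$ and $g\in\mathbb C^V$,*
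$$\min_{g_0\in\mathbb C}\sum_va_v|g_v-g_0|^t\le\frac Cn\sum_{e=(i,j)\ \mathrm{strong}}a_ia_j|\nabla g_e|^t .$$

*Proof.* Let $D$ be the right side without the factor $C$, and let $D_v$ be the part of $D$ coming from edges at $v$. Choose a row $i_0$ with $a_{i_0}\ge1/2$ and $D_{i_0}\le CD/n$, and put $g_0=g_{i_0}$.

Each row $i$ shares with $i_0$ at least $\kappa n/2$ strong neighbors of weight at least $1/2$. Averaging the triangle inequality over them gives $a_i|g_i-g_0|^t\le C(D_i+D_{i_0})$. Averaging in the same way over the strong neighbors of a column $j$ gives
$$a_j|g_j-g_0|^t\le CD_j+\frac Cn\sum_ia_i|g_i-g_0|^t .$$
Now sum over $i$ and $j$. ∎

If $a\equiv1$ and $g$ is real with median zero, we may take $g_0=0$ at the cost of a larger $C$. Indeed, at least half of the $g_v$ are at distance at least $|g_0|$ from $g_0$.

**Lemma A.3.** *A $\delta$-regular array has a real potential. Suppose that $\varphi$ is real, has median zero, and satisfies (A.1) up to an error of at most $\delta$ at each vertex. Then $a_v\le1+o(1)$ for all $v$, and $a_v\ge1-o(1)$ for all light $v$.*

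*Proof.* Put $M=\lfloor1/\delta\rfloor$ and $\varepsilon=\psi(M)+\delta$. The real potentials are the critical points of
$$\sum_eK_e\mathrm e^{\nabla\varphi_e}-\sum_i\varphi_i+y_n\sum_j\varphi_j ,$$
and this function is unchanged when a constant is added to $\varphi$. Take $\varphi$ with median zero. By $\mathrm e^t\ge t+|t|$, (R2) and Lemma A.2, the function is at least
$$\sum_eK_e^M|\nabla\varphi_e|-\varepsilon\sum_v|\varphi_v|\ \ge\ (c-\varepsilon)\sum_v|\varphi_v| .$$
It therefore attains its minimum.

Now let $\varphi$ be as in the statement, and let $\chi_v$ be $\varphi_v$ clipped to $[-1,1]$. Summation by parts gives $\sum_e(S_e-K_e^M)\nabla\chi_e\le C\varepsilon n$. Write
$$S_e-K^M_e=K_e^M(\mathrm e^{\nabla\varphi_e}-1)+(K_e-K_e^M)\mathrm e^{\nabla\varphi_e}.$$
After multiplication by $\nabla\chi_e$, the first term is at least $cK_e^M(\nabla\chi_e)^2$. The second can be negative only if $\nabla\varphi_e<0$, and it is then at least $-2\min(K_e-K_e^M,S_e)$. These minima sum to at most $2\varepsilon$ along a light row and to at most $2$ along a heavy row. Hence $\sum_eK_e^M(\nabla\chi_e)^2\le C\varepsilon n$, and Lemma A.2 gives $\sum_v\chi_v^2\le C\varepsilon n$.

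It follows that $|\varphi_v|\le\varepsilon^{1/3}$ outside a set $B$ with $|B|\le C\varepsilon^{1/3}n$. Put $M'=\lfloor\varepsilon^{-1/6}\rfloor$. For every $v$,
$$r_v+\delta\ \ge\ a_v\sum_{u\notin B}K^{M'}_{vu}a_u\ \ge\ a_v\,\mathrm e^{-\varepsilon^{1/3}}\big(r_v-\psi(M')-\delta-CM'\varepsilon^{1/3}\big).$$
This proves the upper bound. For light $v$, the lower bound follows from $r_v-\delta\le a_v(r_v+\delta)\max_ua_u$. ∎

The next lemma is the main tool for decoupling.

**Lemma A.4.** *Let $K$ be $\delta$-regular and vanish on a sparse set $E$. On the polydisc $\{\zeta\in\mathbb C^E:\max_e|\zeta_e|\le\delta\}$, the array $K+\zeta$ has a potential $\varphi(\zeta)$ that is holomorphic in $\zeta$ and real for real $\zeta$, modulo additive constants. For each $\zeta$ the constant can be chosen so that*

$$\max_v|\Im\varphi_v|\le C\delta,\qquad \max_va_v\le1+o(1),\qquad a_v\ge1-o(1)\ \text{ if } v \text{ is light for } K.\tag{A.3}$$

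*Proof.* Write $\vartheta=\Im\varphi$. Let $\mathcal S$ be the set of pairs $(\zeta,\varphi)$ such that $\zeta$ is in the polydisc, $\varphi$ is a potential for $K+\zeta$ taken modulo constants, and

$$\max\vartheta-\min\vartheta\le\sqrt\delta,\qquad \max_{i,j}a_ia_j\le2.\tag{A.4}$$

We first prove (A.3) for every point of $\mathcal S$.

*Real part.* Put $K'_e=K_e\cos\nabla\vartheta_e$. By (S), this array is $C_1\delta$-regular. The real part of the equations says that $\Re\varphi$ satisfies (A.1) for $K'$ up to an error $8\delta$. Vertices that are light for $K$ are light for $K'$, so Lemma A.3 gives both bounds on $a_v$.

*Imaginary part.* Dividing the equation at $v$ by $a_v$ gives

$$\Big|\sum_uK_{vu}a_u\sin(\vartheta_v-\vartheta_u)\Big|\le8\delta.\tag{A.5}$$

Call $v$ *flat* if $\sum_uK_{vu}a_u|\vartheta_v-\vartheta_u|\le C\delta$. At a maximizer or a minimizer of $\vartheta$, all terms in (A.5) have the same sign. These two vertices are therefore flat.

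By (R1), the maximizer then has a light strong neighbor $v$ with $\vartheta_v\ge\max\vartheta-C\delta$. At this $v$ the negative terms in (A.5) sum to $O(\delta)$, because $K(v)\le C$. So $v$ is flat as well.

Thus each side contains a flat vertex within $C\delta$ of the maximum. Two flat vertices on the same side have values within $C\delta$ of each other, by averaging over their common light strong neighbors. Comparison with the minimizer gives $\max\vartheta-\min\vartheta\le C\delta$.

*The Jacobian.* Let $S_e=(K_e+\zeta_e)\mathrm e^{\nabla\varphi_e}$. If $g$ is in the kernel of the linearized equations, summation by parts against $\bar g$ gives $\sum_eS_e|\nabla g_e|^2=0$. The real part of this sum is at least
$$\frac\kappa{2n}\sum_{e\ \mathrm{strong}}a_ia_j|\nabla g_e|^2-C\delta\min_{g_0}\sum_va_v|g_v-g_0|^2 .$$
By Lemma A.2, $g$ is constant. The equations satisfy one linear relation, since the row equations and the column equations have the same sum. The Jacobian is therefore invertible modulo constants.

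*Continuation.* For fixed $n$ and $K$, the equations and $a_u\le2$ give $a_v\ge r_v/(2K(v)+8\delta)$. Hence $\mathcal S$ is compact. By (A.3), the inequalities (A.4) are strict on $\mathcal S$. The implicit function theorem now shows that the projection of $\mathcal S$ to the polydisc is a local homeomorphism with holomorphic local inverses.

The set $\mathcal S$ contains the real potential at $\zeta=0$, so the projection is a covering map. Since the polydisc is simply connected, there is a unique continuous section through that point. For real $\zeta$, the conjugate of this section is another lift with the same value at $0$, and so the two coincide. ∎

### A.3. Ratios of matching polynomials

For an array $S$ and $U\subseteq V$, let
$$\mu_U(z)=\sum_{\mathcal M}(-1)^{|\mathcal M|}z^{|U|-2|\mathcal M|}\prod_{e\in\mathcal M}S_e ,$$
where $\mathcal M$ ranges over the matchings inside $U$. For the data, $\mu_V(z)=z^{n-p}P_n(z^2)$. Put $g_{v,U}=\mu_{U\setminus v}/\mu_U$. Sorting matchings by the partner of $v$ gives

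$$\mu_U=\mu_{U\setminus v}\Big(z-\sum_{u\in U\setminus v}S_{vu}\,g_{u,U\setminus v}\Big).\tag{A.6}$$

Suppose first that $S\ge0$ and $S(v)=r_v$. Induction on $|U|$ in (A.6) shows that $\mu_U\neq0$, with the following bounds, in each of two regions:

$$|g_{i,U}|\le y_n^{-1/2}\ \text{ and }\ |g_{j,U}|\le1\qquad\text{if } |z|\ge1+\sqrt{y_n};\tag{A.7}$$

$$\Im g_{v,U}\le0\ \text{ and }\ |g_{v,U}|\le2/\eta\qquad\text{if }\Im z\ge\eta>0.\tag{A.8}$$

The lower half-plane is symmetric. This proves that the roots of $P_n$ lie in $[0,(1+\sqrt{y_n})^2]$.

Let $\Omega=\mathbb C\setminus[-\sqrt b,\sqrt b]$. On $\Omega$, define $q$ and $w$ by
$$z^2=1+y+\sqrt y\,(q+q^{-1}),\qquad|q|<1,\qquad w=q/\sqrt y .$$
Put $m_i=(1+w)/z$ for rows and $m_j=(1+yw)/z$ for columns. These functions are analytic and nonzero on $\Omega$, and
$$m_i=\frac1{z-m_j},\qquad m_j=\frac1{z-ym_i},\qquad m_im_j=w .$$

For a subgraph $H$ of maximum degree at most $2$, possibly with isolated vertices, define
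$$F_H(z)=\prod_{e\in H}\mathrm e^{\nabla\varphi_e/2}\cdot\frac{\mu_{V\setminus V(H)}(z)}{\mu_V(z)\prod_{v\in V(H)}m_v(z)} .$$

**Lemma A.5.** *In the setting of Lemma A.4, let $S=(K+\zeta)\mathrm e^{\nabla\varphi(\zeta)}$. The following hold uniformly in $\zeta$ and in $z$ on compact subsets of $\Omega$.*

*(i) For all $U$ and $v\in U$, we have $\mu_U\ne0$ and $|g_{v,U}|\le C$.*

*(ii) If $v\in U$ is light and $|V\setminus U|\le\delta n$, then $g_{v,U}=m_v+o(1)$.*

*(iii) If $H$ has $\ell\le\delta n$ vertices, of which $h$ are heavy, then $|F_H-1|\le(1+o(1))^\ell C^h-1$.*

*Proof.* On $E$ we have $|S_e|\le2\delta$, and elsewhere $S_e$ has argument $O(\delta)$. Since $S(v)=r_v$, it follows that
$$\sum_{e\ni v}|S_e|\le r_v+C\delta,\qquad\sum_{e\ni v}\big|S_e-|S_e|\big|\le C\delta .$$
For fixed $\eta>0$, the induction for (A.7) therefore still works when $|z|>\sqrt b+\eta$. The induction for (A.8) also works, because the bracket in (A.6) has imaginary part at least $\eta-C\delta/\eta\ge\eta/2$. The connected open sets
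$$\Omega_\eta=\{|z|>\sqrt b+\eta\}\cup\{|\Im z|>\eta\}$$
exhaust $\Omega$, which proves (i).

Let $v$ be light and let $B\subset V$ have at most $3\delta n$ elements. By (R2) with $M=\lfloor\delta^{-1/2}\rfloor$,
$$\sum_{u\in B}|S_{vu}|\le2\big(K(v)-K^M(v)+3M\delta\big)+8\delta=o(1).$$
Let $\Delta_t$ be the maximum of $|g_{v,U}-m_v|$ over all $U$ with $|V\setminus U|\le t$ and all light $v\in U$. Subtract the equations for $1/g_{v,U}$ and $1/m_v$, and take for $B$ the heavy vertices together with $V\setminus U$. For $|z|$ above a large constant and $t\le2\delta n$, this gives
$$\Delta_t\le\tfrac12\Delta_{t+1}+o(1).$$
Iterating $\lfloor\delta n\rfloor$ times proves (ii) for such $z$. By (i), Vitali's theorem applies along any sequence of choices of $K,\zeta,v,U$, and extends (ii) to compact subsets of $\Omega_\eta$.

Finally, delete the vertices of $H$ one at a time. This writes $F_H$ as a product of $\ell$ factors of the form $\mathrm e^{\pm\deg_H(v)\varphi_v/2}g_{v,U}/m_v$, with the plus sign for rows. By (A.3), (i) and (ii), each factor is bounded, and it equals $1+o(1)$ when $v$ is light. This gives (iii). ∎

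## Appendix B. Proofs of Theorems 1 and 2

Fix $\delta$ as in Lemma A.1, and let $\mathcal R$ be the event that the data array is $\delta$-regular. On $\mathcal R$ the matrix $\mathbf X$ exists, by Lemma A.3. Put
$$\mathbf A=\begin{pmatrix}\mathbf 0&\mathbf X\\ \mathbf X^\top&\mathbf 0\end{pmatrix},\qquad Z(z)=\frac{\det(z-\mathbf A)}{\mu_V(z)}=\frac{\det(z^2-\mathbf R_n)}{P_n(z^2)} .$$

For a subgraph $H$, let $|H|$ be its number of edges, $c(H)$ its number of cycles, and $x_H=\prod_{e\in H}x_e$. Expand the determinant over permutations. The fixed points and transpositions form a matching polynomial. Each longer cycle has two orientations and contributes $-2\prod X_e$. Hence

$$Z(z)=\sum_H(-2)^{c(H)}\,w^{|H|/2}\,x_H\,F_H(z),\tag{B.1}$$

where $H$ ranges over the vertex-disjoint unions of cycles, including the empty one.

Let $d=\lceil\log^2n\rceil$. Let $Z_d$ be the part of (B.1) with $|H|\le2d$, and let $Z_d^0$ be the same sum with $F_H$ replaced by $1$.

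### B.1. Decoupling

**Lemma B.1.** *For each compact subset of $\Omega$ there is a sequence $\varepsilon\to0$ with the following property. Let $H,H'$ have maximum degree at most $2$ and at most $2d$ vertices each, and put $\ell=|V(H)|+|V(H')|$. Then for all $z$ in the subset,*
$$\Big|\mathbb E\big[\mathbb 1_{\mathcal R}\,x_Hx_{H'}(F_H-1)\overline{(F_{H'}-1)}\big]\Big|\le\varepsilon(1+\varepsilon)^\ell\Big(\frac\varepsilon n\Big)^{|H\triangle H'|}\prod_{e\in H\cap H'}T_e+\mathrm e^{-n^{1/3}} .$$

*Proof.* The edge set $E=H\cup H'$ is sparse. Let $K^\circ$ be $K$ with its entries on $E$ set to zero, and let $\mathcal R_E$ be the event that $K^\circ$ is $\delta/C_1$-regular. This event is independent of $(x_e)_{e\in E}$. By (S) and Lemma A.1, it has probability at least $1-\mathrm e^{-\sqrt n}$.

On $\mathcal R_E$, every nonnegative array that agrees with $K^\circ$ outside $E$ is $\delta$-regular. In particular $\mathcal R_E\subseteq\mathcal R$. By Lemma A.5 and independence, replacing $\mathcal R$ by $\mathcal R_E$ changes the expectation by at most
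$$C^\ell\,\mathbb P(\mathcal R_E^c)\,\mathbb E|x_Hx_{H'}|\le\mathrm e^{-n^{1/3}} .$$

Condition on $K^\circ$ and assume that $\mathcal R_E$ holds. Regard
$$\Psi=(F_H(z)-1)(F_{H'}(\bar z)-1)$$
as a function of $(K_e)_{e\in E}$. Put $O=H\triangle H'$ and $\partial_e\Psi=\Psi-\Psi|_{K_e=0}$. For $e\in O$, the centered variable $x_e$ occurs exactly once in $x_Hx_{H'}$. Therefore
$$\mathbb E\big[x_Hx_{H'}\Psi\,\big|\,K^\circ\big]=\mathbb E\Big[x_Hx_{H'}\Big(\prod_{e\in O}\partial_e\Big)\Psi\,\Big|\,K^\circ\Big].$$

Call $e\in E$ *large* if $K_e>\delta/8$, and let $h_1$ be the number of large edges. Let $h_0$ be the number of vertices of $H\cup H'$ with $K^\circ(v)>r_v+\delta/2$. In any array obtained from $K$ by setting some entries on $E$ to zero, at most $h_0+2h_1$ vertices of $H\cup H'$ are heavy.

For each large $e\in O$, expand $\partial_e$ into its two terms. In each resulting term, apply Lemmas A.4 and A.5 with the remaining edges of $O$ as the complex variables. They show that $\Psi$ extends holomorphically to the polydisc of radius $\delta$, where it is bounded by
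$$\Lambda=(1+o(1))^\ell C^{h_0+h_1}-1 .$$
The iterated difference in these variables vanishes whenever one of them is zero. The Schwarz lemma, applied in each variable, thus gives
$$\Big|\Big(\prod_{e\in O}\partial_e\Big)\Psi\Big|\le\Lambda\prod_{e\in O}16\min(K_e/\delta,1).$$

We now take expectations, dropping the indicator of $\mathcal R_E$. By (A.2), the independence of the sums on each side, and the Cauchy–Schwarz inequality, $\mathbb EC^{h_0}\le(1+o(1))^\ell$. The variable $h_0$ is independent of $(x_e)_{e\in E}$, and $C^{h_1}$ is a product over these edges. By (A.2),
$$\mathbb E\big[K_eC^{\mathbb 1\{e\text{ large}\}}\big]=(1+o(1))T_e,\qquad \mathbb E\big[|x_e|\min(K_e/\delta,1)C^{\mathbb 1\{e\text{ large}\}}\big]=o(1/n).$$

For some $\varepsilon'\to0$, we obtain the bound $\prod_{e\in H\cap H'}T_e$ multiplied by
$$(1+\varepsilon')^\ell-1\quad\text{if }O=\emptyset,\qquad(1+\varepsilon')^\ell(\varepsilon'/n)^{|O|}\quad\text{if }O\ne\emptyset .$$
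Take $\varepsilon=\sqrt{\varepsilon'}$ and use $(1+\varepsilon^2)^\ell-1\le\varepsilon(1+\varepsilon)^\ell$. ∎

### B.2. The limit of the cycle expansion

For $k\ge2$, put
$$\xi_k=\sum_{\gamma\text{ a cycle of length }2k}x_\gamma,\qquad v_k=\frac{\operatorname{tr}(\mathbf T\mathbf T^\top)^k}{2k}.$$
The Schur test gives $\|\mathbf T\|^2\le y+o(1)$, and $\operatorname{tr}\mathbf T\mathbf T^\top\le C$. Hence

$$\mathbb E\xi_k^2=\sum_{|\gamma|=2k}\prod_{e\in\gamma}T_e\le v_k\le C(y+o(1))^k .\tag{B.2}$$

For fixed $0<s<y^{-1/2}$ it follows that

$$\sum_H6^{c(H)}\prod_{e\in H}(sT_e)\le\exp\Big(6\sum_{k\ge2}s^{2k}v_k\Big)\le C,\tag{B.3}$$

where $H$ ranges over the vertex-disjoint unions of cycles. Define

$$\mathcal E_n=\exp\Big(-2\sum_{k\ge2}w^k\xi_k-2\sum_{k\ge2}w^{2k}v_k\Big).\tag{B.4}$$

**Lemma B.2.** *Any fixed finite collection of the variables $\xi_k/\sqrt{v_k}$ converges to independent standard normal variables. Moreover, as functions of $w$, $Z_d^0-\mathcal E_n\to0$ in probability, uniformly on compact subsets of $\{|w|<y^{-1/2}\}$.*

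*Proof.* Let $\Xi(k_1,\dots,k_m)$ be the sum of $x_{\gamma_1}\cdots x_{\gamma_m}$ over all ordered tuples of vertex-disjoint cycles of lengths $2k_1,\dots,2k_m$.

Suppose first that the $W_e$ are uniformly bounded. A mixed moment of the $\xi$'s and $\Xi$'s is a sum over tuples of cycles of some total length $2t$. Each term is $O(n^{-t})$, and it vanishes unless every edge that is used is used at least twice. The union of the cycles then has at most $t$ edges and minimum degree at least $2$, so it has at most $t$ vertices. Equality holds only if the cycles coincide in pairs and different pairs are vertex-disjoint. A pair of length $2k$ contributes $v_k+o(1)$, and two cycles from the same $\Xi$ cannot be paired.

Up to $o(1)$, these are the mixed moments of independent $N(0,v_k)$ variables and their Wick products. This proves the asymptotic normality. Expanding the square, it also shows that $\Xi(k_1,\dots,k_m)$ differs by $o(1)$ in $L^2$ from the corresponding Wick polynomial in the $\xi$'s.

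In general, truncate $W_e$ at $W_e^2\le M$ and recenter. Distinct multilinear monomials are orthogonal, so each $\xi$ and $\Xi$ changes by $O(\psi(M)^{1/2})$ in $L^2$. Each $v_k$ changes by $O(\psi(M))$. Letting $M\to\infty$ extends both conclusions, the second in probability.

The generating function of the Wick polynomials is $\exp\big(\sum_kt_k\xi_k-\frac12\sum_kt_k^2v_k\big)$. Taking $t_k=-2w^k$ shows that each Taylor coefficient of $Z_d^0-\mathcal E_n$ tends to zero in probability. Both functions are bounded in probability on compact subsets of the disc: $\mathcal E_n$ by (B.2), and $Z_d^0$ by orthogonality and (B.3). Cauchy's estimates complete the proof. ∎

**Lemma B.3.** *Outside any fixed neighborhood of $[-\sqrt b,\sqrt b]$, we have $\sup_z|Z_d-\mathcal E_n|\to0$ in probability.*

*Proof.* Fix a compact subset of $\Omega$. Choose $\rho$ with $\rho^2<y^{-1/2}$ such that $(1+\varepsilon)|w|^{1/2}\le\rho$ on it for large $n$.

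Expand $\mathbb E\big[\mathbb 1_{\mathcal R}|Z_d-Z_d^0|^2\big]$ and apply Lemma B.1. There are at most $\exp(C\log^3n)$ pairs $H,H'$, so the additive errors contribute $o(1)$. Using $\rho\varepsilon/n\le\rho^2T_e$ on the edges of $H\setminus H'$, we bound the rest by

$$\varepsilon\sum_{|H|\le2d}2^{c(H)}\prod_{e\in H}(\rho^2T_e)\ \sum_{H'}2^{c(H')}(\rho\varepsilon/n)^{|H'\setminus H|}.\tag{B.5}$$

The inner sum is at most $\prod_\gamma\big(1+2(\rho\varepsilon/n)^{|\gamma\setminus H|}\big)$, where $\gamma$ ranges over all cycles. The cycles contained in $H$ contribute $3^{c(H)}$.

Consider a cycle with exactly $k\ge1$ edges outside $H$. Removing these edges leaves $k$ pieces, each a single vertex or an oriented path in $H$. The ordered list of pieces determines the cycle. There are thus at most $(p+n+8d^2)^k\le(Cn)^k$ such cycles. The inner sum is therefore at most
$$3^{c(H)}\exp\Big(2\sum_{k\ge1}(C\varepsilon)^k\Big)\le C\,3^{c(H)} .$$

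By (B.3), the expression (B.5) is $O(\varepsilon)$. The mean value inequality for holomorphic functions turns this into uniform convergence in probability on closed curves in $\Omega$. On $\mathcal R$, the function $Z_d-Z_d^0$ is holomorphic outside $[-1-\sqrt{y_n},1+\sqrt{y_n}]$, including at infinity. The maximum principle and Lemma B.2 give the result. ∎

### B.3. Completion of the proofs

The functions $Z$, $Z_d$ and $\mathcal E_n$ are even in $z$. We now regard them as functions of $\lambda=z^2$.

Let $\Gamma$ be any ellipse with foci $0$ and $b$. On and outside $\Gamma$, the exponent in (B.4) is uniformly $O_P(1)$. By Lemma B.3, with probability tending to one $Z_d$ has no zero there, and
$$\log Z_d=\log\mathcal E_n+o_P(1)$$
uniformly, where both logarithms vanish at infinity.

The term of (B.1) indexed by $H$ is $O(\lambda^{-|H|/2})$ at infinity. So $\log Z_d$ has the same first $d$ Laurent coefficients as
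$$\log Z=-\sum_{k\ge1}\frac{G_n(x^k)}{k\lambda^k}.$$
Consequently, for all polynomials $Q$ of degree at most $d$ simultaneously,

$$G_n(Q)=-\frac1{2\pi\mathrm i}\oint_\Gamma Q'(\lambda)\log Z_d\,\mathrm d\lambda .\tag{B.6}$$

*Proof of Theorem 1.* Given $\eta>0$, take $\Gamma$ inside $\{|\lambda|\le b+\eta\}$, and let $Q=x^d$. Then
$$\lambda_1^d\le\operatorname{tr}\mathbf R_n^d\le p(1+\sqrt{y_n})^{2d}+O_P\big(d(b+\eta)^d\big).$$
Since $d/\log n\to\infty$, we have $\lambda_1\le b+2\eta$ with probability tending to one.

Differentiating the definition of $P_n$ and using Lemma A.5, we find on $\mathcal R$ that
$$\frac{P_n'(z^2)}{pP_n(z^2)}=\frac1{pz}\sum_ig_{i,V}(z)\longrightarrow\frac{1+w}{z^2}=\int\frac{\mathrm dF_y(x)}{z^2-x}.$$
The moments of the empirical distribution of the $\nu_i$ therefore converge to those of $F_y$. By (B.6), $G_n(x^k)=O_P(1)$ for fixed $k$, so the same holds in probability for the $\lambda_i$. This proves convergence to $F_y$, which also gives $\lambda_1\ge b-o_P(1)$. ∎

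*Proof of Theorem 2.* Choose $\Gamma$ so that $f$ is analytic inside a larger ellipse with the same foci. Let $Q$ be the Chebyshev expansion of $f$ on $[0,b]$, truncated at degree $d$. On and inside $\Gamma$, both $f-Q$ and $f'-Q'$ are $O(\mathrm e^{-cd})=o(1/n)$. By Theorem 1, with probability tending to one all the $\lambda_i$ and $\nu_i$ lie inside $\Gamma$. Hence (B.6) gives
$$G_n(f)=-\frac1{2\pi\mathrm i}\oint_\Gamma f'(\lambda)\log\mathcal E_n\,\mathrm d\lambda+o_P(1).$$

Integration by parts and the substitution $\lambda=1+y+\sqrt y(q+q^{-1})$, which reverses orientation, give
$$\frac1{2\pi\mathrm i}\oint_\Gamma f'(\lambda)q^k\,\mathrm d\lambda=kf_k .$$
Inserting (B.4), we obtain

$$G_n(f)=\sum_{k\ge2}2k\,y^{-k/2}f_k\,\xi_k+\sum_{k\ge2}4k\,y^{-k}v_kf_{2k}+o_P(1).\tag{B.7}$$

The $f_k$ decay exponentially, and $2kv_k=y_n^k\tau_k$. The second sum is therefore $\beta_n(f)+o(1)$. By (B.2), the tails of the first sum are uniformly small in $L^2$. By Lemma B.2, the first sum is asymptotically normal with variance $s_n^2(f)+o(1)$. This variance is bounded, and it is bounded away from zero because $f$ is not affine. ∎

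## Appendix C. Proofs of Propositions 2 and 3

*Proof of Proposition 2.* Flipping the signs of $\mathbf X$ is the same as flipping the signs of $\mathbf W$. The flipped array satisfies Assumption A and has the same $\mathbf T$ and $P_n$. So (B.7) applies to it.

Take the original array together with two independently flipped copies. The moment computation in Lemma B.2 applies to the three arrays jointly. A pair of equal cycles taken from different arrays has mean zero. The three standardized statistics thus converge to independent standard normal variables.

As in Hoeffding (1952), it follows that the conditional distribution function of the flipped statistic at any point $t$ has mean tending to $\Phi(t)$ and second moment tending to $\Phi(t)^2$. It therefore converges to $\Phi$ in probability, and the convergence is uniform by monotonicity. Hence

$$\pi_n(f)=1-\Phi\Big(\frac{G_n(f)-\beta_n(f)}{s_n(f)}\Big)+o_P(1),\tag{C.1}$$

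and Theorem 2 completes the proof. ∎

*Proof of Proposition 3.* At $\lambda=(1+h)(y+h)/h$ we have $q=h/\sqrt y$. Hence $f_k=(h/\sqrt y)^k/k$ for $k\ge1$. Under the Gaussian null, $s_n(f)=2\varrho_h$, and (B.7) reads
$$G_n(f)-\beta_n(f)=2\sum_{k\ge2}(h/y)^k\xi_k+o_P(1).$$
The series may be cut at any index tending to infinity. By contiguity, these statements and (C.1) also hold under the alternative.

It remains to find the law of the $\xi_k$ under the alternative; compare Banerjee and Ma (2018). We may write $x_{ij}=x^0_{ij}+\sqrt h\,u_it_j$, where the $x^0_{ij}$ and $t_j$ are independent $N(0,1/n)$ variables. Condition on $\mathbf u$ and $\mathbf t$. In probability, their norms tend to $1$ and their largest coordinates tend to $0$.

Expand each $x_\gamma$ into noise and signal factors. The pure noise terms give a null copy of $\xi_k$. The pure signal terms give $h^k/(2k)+o_P(1)$.

In a mixed term, the noise edges form $m\ge1$ disjoint paths with, say, $\ell$ edges in total. After summation over the remaining vertices, the coefficient of this noise monomial is at most $C$ times the product of $|u_i|$ or $|t_j|$ over the $2m$ endpoints. The paths have $\ell-m$ interior vertices. By orthogonality, these terms have variance $O(n^{\ell-m}n^{-\ell})=O(1/n)$.

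Thus $\xi_k$ is shifted by $h^k/(2k)$, and the standardized statistic converges to $N(\varrho_h,1)$. With (C.1), this gives (3). ∎

## Appendix D. Proof of Theorem 3

**Lemma D.1.** *Under model (1) and Assumptions A and B, for deterministic unit vectors $\mathbf s,\mathbf t\in\mathbb R^V$ and $\eta>0$,*
$$\sup_{|z|\ge\sqrt b+\eta}\Big|\mathbf s^\top(z-\mathbf A)^{-1}\mathbf t-\sum_vs_vt_vm_v(z)\Big|\xrightarrow{P}0 .$$

*Proof.* By Theorem 1, $\|\mathbf A\|\to\sqrt b$ in probability. It is therefore enough to show that each Laurent coefficient of the difference tends to zero. Cramer's rule and the expansion leading to (B.1) give

$$Z(z)\,\mathbf s^\top(z-\mathbf A)^{-1}\mathbf t=\sum_{v,v'}s_vt_{v'}\sum_H(-2)^{c(H)}x_HF_H\prod_{u\in V(H)}m_u .\tag{D.1}$$

Here $H$ is a vertex-disjoint union of cycles and of one path from $v$ to $v'$. The path is a single vertex if $v=v'$. Fix $\ell_0$ and keep only the graphs with at most $\ell_0$ vertices. This leaves the coefficients of $z^{-1},\dots,z^{-\ell_0}$ unchanged. Let $z$ lie on a fixed large circle.

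By Lemma B.1, replacing $F_H$ by $1$ has mean square error on $\mathcal R$ at most
$$o(1)+C\varepsilon\sum|s_vt_{v'}s_ut_{u'}|\,n^{-|H\cup H'|},$$
where the sum is over pairs $H,H'$ with path endpoints $v,v'$ and $u,u'$. Regard these endpoints as four marks, and fix one of the finitely many isomorphism types of the marked pair. Sum over the position of each vertex.

- An unmarked vertex has degree at least $2$ and contributes at most $Cn$.
- A vertex with one mark has degree at least $1$ and contributes at most $C\sqrt n$.
- A vertex with several marks contributes at most $1$.

The product of these contributions is at most $Cn^{|H\cup H'|}$, so the error is $o(1)$.

After the replacement, orthogonality shows that the terms with $v\ne v'$ have total mean square $O(1/n)$. In the terms with $v=v'$, allowing the cycles to pass through $v$ costs $O(n^{-1/2})$ in $L^2$. So each Laurent coefficient of (D.1) differs by $o_P(1)$ from that of $Z_d^0\sum_vs_vt_vm_v$.

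By Lemmas B.2 and B.3, each coefficient of $Z$ is $O_P(1)$ and differs from that of $Z_d^0$ by $o_P(1)$. Both series have constant term $1$. Dividing by $Z$ completes the proof. ∎

*Proof of Theorem 3.* Put $\mathbf W'=\mathbf W+\mathbf L$. We construct a centered array $\mathbf W''$ with the same absolute values, and hence the same scaling factors.

By Assumption A, there is a fixed $M$ such that, for large $n$,
$$\mathbb E\big[|W_e'|\mathbb 1_{\{0<W'_e\le M\}}\big]\ge c,\qquad\mathbb E\big[|W_e'|\mathbb 1_{\{-M\le W'_e<0\}}\big]\ge c .$$
When $W'_e$ has the sign of $L_e$ and $|W'_e|\le M$, flip its sign with a probability chosen to make the result $W''_e$ centered. Do this independently for each $e$. The required probability is $O(|L_e|)$.

The array $\mathbf W''$ satisfies Assumption A, and $\mathbb E(W_e'')^2=nT_e+o(1)$ uniformly. As noted in Section A.1, Theorem 1 and all the lemmas apply to it. Let $\mathbf X''$ be its normalized version.

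The entries of $\mathbf B=\mathbf W'-\mathbf W''-\mathbf L$ are independent, centered and bounded, and their variances are uniformly $o(1)$. For independent centered entries, the inequality of Latała (2005) states that
$$\mathbb E\|\mathbf B\|\le C\Big[\max_i\Big(\sum_j\mathbb EB_{ij}^2\Big)^{1/2}+\max_j\Big(\sum_i\mathbb EB_{ij}^2\Big)^{1/2}+\Big(\sum_{i,j}\mathbb EB_{ij}^4\Big)^{1/4}\Big].$$
Thus $\|\mathbf B\|=o_P(\sqrt n)$. Since $\max_va_v\le1+o_P(1)$, we have in spectral norm

$$\mathbf X=\mathbf X''+n^{-1/2}\operatorname{diag}(\sqrt{a_i})\,\mathbf L\operatorname{diag}(\sqrt{a_j})+o_P(1).\tag{D.2}$$

The middle term has rank at most $k_0$. Theorem 1 and Weyl's inequalities give (i). They also give $\lambda_k\ge b-o_P(1)$ for every fixed $k$.

For (ii), each vertex is light with probability tending to one, uniformly, by (A.2). Lemma A.3 then gives $\sum_vs_v^2(\sqrt{a_v}-1)^2=o_P(1)$ for any deterministic unit vector $\mathbf s$. Applying this to the singular vectors of $\mathbf L$ reduces (D.2) to
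$$\mathbf X=\mathbf X''+\mathbf L/\sqrt n+o_P(1).$$

We finish with the determinant argument of Benaych-Georges and Nadakuditi (2012). Write $\mathbf L/\sqrt n=\mathbf U_1\boldsymbol\Theta\mathbf U_2^\top$ for a singular value decomposition with $k_0$ columns. Let $\mathbf U=\operatorname{diag}(\mathbf U_1,\mathbf U_2)$, and let $\mathbf A''$ be the symmetrization of $\mathbf X''$. The singular values of $\mathbf X''+\mathbf L/\sqrt n$ above $\|\mathbf X''\|$ are, with multiplicity, the zeros in that range of
$$\det\left(\mathbf I-\begin{pmatrix}\mathbf 0&\boldsymbol\Theta\\ \boldsymbol\Theta&\mathbf 0\end{pmatrix}\mathbf U^\top(z-\mathbf A'')^{-1}\mathbf U\right).$$

By Lemma D.1, this determinant converges in probability to $\prod_k(1-\theta_k^2w(z))$, uniformly on $|z|\ge\sqrt b+\eta$. On $(\sqrt b,\infty)$ the function $w$ decreases from $y^{-1/2}$ to $0$, with nonzero derivative. The $k$th factor therefore has a zero there exactly when $\theta_k^2>\sqrt y$. The zero is simple and satisfies
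$$z^2=\frac{(1+w)(1+yw)}{w}=\frac{(1+\theta_k^2)(y+\theta_k^2)}{\theta_k^2}.$$
Rouché's theorem and the lower bound on $\lambda_k$ give (ii). ∎
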